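# Degree-Free Optimal Mixing of Random and Systematic Scans for Colourings with Fewer Than 2Δ Colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how fast single-site Gibbs samplers mix on the proper $q$-colourings of an $n$-vertex graph whose maximum degree $\Delta$ may grow with $n$. Vigoda proved rapid mixing for $q>11\Delta/6$, but on general graphs the optimal order in this range has been known only for bounded $\Delta$. We remove that restriction. For $q\ge(11/6+\delta)\Delta$, the Glauber dynamics mixes in $O_\delta(n\log n)$ updates, and the systematic scan mixes in $O_\delta(\log n)$ sweeps in every order. The same bounds hold on triangle-free graphs for $q\ge(\alpha^*+\delta)\Delta$, where $\alpha^*\approx1.763$. The proof regards a Gibbs sampler as a block Gauss–Seidel method for relative entropy and inserts one extra exact update of a block, which resembles a device that Sun, Toh and Yang introduced for the three-block ADMM. The extra update costs a proximal term and leaves a quadratic quantity, which influence bounds control with no loss in $\Delta$. We also obtain degree-free entropy contraction for every scan of the hard-core model in its uniqueness regime.

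## 1 Introduction

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most $\Delta$. We want to sample from

$$
(\mathbf C)\qquad \mu=\text{the uniform law on }\{x\in[q]^V\mid x_u\ne x_v\ \text{ for all } uv\in E\}.
$$

Problem $(\mathbf C)$ belongs to the class of spin systems

$$
(\mathbf S)\qquad \mu(x)\ \propto\ \prod_{u\in V}w_u(x_u)\prod_{uv\in E}w_{uv}(x_u,x_v),\qquad x\in[q]^V,
$$

with nonnegative weights. The standard samplers for $(\mathbf S)$ repeatedly redraw one spin from its conditional law given the others. The *Glauber dynamics*, or random scan, picks the vertex uniformly. The *systematic scan* visits the vertices in a prescribed order.

For $q\ge(2+\delta)\Delta$, both samplers are well understood. Jerrum [21] proved that the Glauber dynamics mixes in $O_\delta(n\log n)$ updates. Dyer, Goldberg and Jerrum [15] and Hayes [18] proved that $O_\delta(\log n)$ sweeps suffice for any scan. These arguments rest on Dobrushin-type conditions, which fail below $2\Delta$.

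Vigoda [24] reached $q>11\Delta/6$ with the flip dynamics, which recolours small two-coloured components. The threshold was later lowered slightly in [8], and to $1.809\Delta$ for $\Delta\ge125$ in [6]. Comparison with the flip dynamics gives a bound for the Glauber dynamics that is at least quadratic in $n$. Liu [22] and Blanca et al. [3] recovered the order $n\log n$ through the entropy method of Chen, Liu and Vigoda [13], with constants that depend on $\Delta$ and $q$.

For unbounded degree, the order $n\log n$ is known under girth and minimum-size conditions on $\Delta$, as in [19]. Without such conditions, the closest results concern the spectral gap. Improving on Jain, Pham and Vuong [20], Chen and Feng [9] derived the optimal relaxation time $O(n)$ from coupling independence and applied this to triangle-free graphs. A relaxation time of $O(n)$ yields a mixing time of $O(n^2\log q)$. Degree-free entropy bounds are known for two-spin systems [10, 11], through arguments that vary the external field.

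Less is known about the systematic scan. The general comparison with the Glauber dynamics loses a polynomial factor in $n$ [17]. Blanca and Zhang [5] treated monotone systems, a class that does not include colourings. Very recently, Blanca and Rafid [4] derived optimal scan bounds from approximate tensorization of entropy when the interaction degree is bounded. To our knowledge, it has remained open for both samplers whether the optimal bounds hold on all graphs throughout Vigoda's range.

We prove that they do. For every $\delta>0$ there is a constant $C_\delta$ such that, whenever $q\ge(11/6+\delta)\Delta$, total variation distance $\varepsilon$ is reached after

$$
C_\delta\, n\log\frac{n\log q}{\varepsilon}\ \text{ Glauber updates},\qquad\text{or}\qquad C_\delta\log\frac{n\log q}{\varepsilon}\ \text{ sweeps in any order}.
$$

The term $\log q$ is harmless: it is absorbed when $q\le3n$, and [21, 15] apply for larger $q$. The order $n\log n$ cannot be improved for the Glauber dynamics, even on a graph without edges.

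The idea has an analogue in convex optimization. Sun, Toh and Yang [23] made the three-block ADMM with a linear third block convergent by replacing the cycle $1\to2\to3$ with $1\to3\to2\to3$. The extra half step minimizes exactly over the third block. That block can then be eliminated, and the price is an explicit proximal term.

A Gibbs update is also an exact block minimization, with relative entropy as the objective, and our proof contains a similar step. Before estimating the entropy of one spin, we update that spin once more. This half step occurs only in the analysis. It splits the entropy into a proximal term and the entropy of a law with *bounded density*. The second part is comparable to a quadratic form even when the spin probabilities are as small as $1/q$. We use no theorem from [23].

Section 2 describes the samplers and our assumptions. Section 3 develops the half step and proves entropy contraction for $(\mathbf S)$, first for the random scan and then for the systematic scan. Section 4 verifies the assumptions for colourings and for the hard-core model. Section 5 concludes.

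**Notation.** We write $D(\cdot\|\cdot)$ for relative entropy and put $h(s)=s\log s-s+1$, so that $D(r\|p)=\sum_c p(c)\,h(r(c)/p(c))$. Such sums run over the support of $p$. The norm $\|\cdot\|_{\rm TV}$ is half the $\ell_1$ norm, and $N(u)$ is the set of neighbours of $u$.

## 2 Preliminaries

Let $\mu$ be as in $(\mathbf S)$, with support $\Omega$ and smallest positive probability $\mu_{\min}$. A *pinning* $\tau$ on $T\subseteq V$ is an assignment of spins to $T$ that has positive probability. Vertices outside $T$ are *free*. We write $\mu^\tau$ for the conditional law and $\mu^\tau_U$ for its marginal on $U$. Let $P_u$ be the kernel that redraws the spin at $u$ from its conditional law.

> **Algorithm RS (random scan).** In each step, choose $u\in V$ uniformly and apply $P_u$.
>
> **Algorithm SS (systematic scan).** Number the vertices $1,\dots,n$ in any way. In each sweep, apply $P_1,P_2,\dots,P_n$ in turn.

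For a law $\nu$ on $\Omega$ and disjoint sets $U,T$, define

$$
I(U\mid T)=I_\nu(U\mid T)=\sum_\tau\nu_T(\tau)\,D(\nu^\tau_U\|\mu^\tau_U),\qquad \ell_u(\nu)=I_\nu(u\mid V\setminus\{u\}).
$$

We omit $T$ when it is empty. The chain rule reads

$$
I(U\cup U'\mid T)=I(U\mid T)+I(U'\mid T\cup U).\tag{1}
$$

In particular,

$$
D(\nu\|\mu)=D(\nu P_u\|\mu)+\ell_u(\nu),\qquad \ell_u(\nu)=D(\nu\|\nu P_u).\tag{2}
$$

Thus $\nu P_u$ minimizes $D(\cdot\|\mu)$ over the conditional law at $u$, and $\ell_u$ is the associated proximal term. If $T$ contains $N(u)$, further pinning does not change $\mu_u^\tau$. Convexity of $D$ then gives

$$
I(u\mid T)\le\ell_u(\nu)\qquad\text{if } N(u)\subseteq T,\ u\notin T.\tag{3}
$$

For distinct free vertices $u,v$, define the influence

$$
t^\tau(u,a;v)=\|\mu_v^{\tau,u\leftarrow a}-\mu_v^\tau\|_{\rm TV},
$$

and set it to zero if $\mu^\tau_u(a)=0$.

**Assumption 2.1.** There are constants $M\ge1$, $\zeta\ge2$ and $A\ge1$ such that the following hold for every pinning $\tau$ and every free vertex $u$.

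- **(a)** For every spin $a$, $\ \sum_{v\ne u\text{ free}}t^\tau(u,a;v)\le M$.
- **(b)** For every pinning $\sigma$ that extends $\tau$ and leaves $u$ free, $\ \mu_u^\sigma\le\zeta\mu_u^\tau$.
- **(c)** For every free $v\in N(u)$ and all feasible spins $a,a'$ at $u$, $\ \|\mu_v^{\tau,u\leftarrow a}-\mu_v^{\tau,u\leftarrow a'}\|_{\rm TV}\le A/(A+\Delta)$.
- **(d)** If $u$ and $v\in N(u)$ are the only free vertices, then $\mu^\tau_{uv}(a,b)\le(1+A/\Delta)\,\mu_u^\tau(a)\mu_v^\tau(b)$ for all $a,b$.

**Remark 2.1.** Part (a) is the row-sum form of spectral independence. Part (b) is a version of the marginal stability of [10]. Parts (c) and (d) say that one edge has an effect of order $1/\Delta$. None of the constants needs to be small, and no lower bound on the marginals is imposed. Every $\mu^\tau$ inherits the assumption.

We shall use three standard facts.

**Theorem 2.1.** *Let $r,p$ be laws on a finite set, with $r\ll p$.*

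1. *(Variational inequality.) For $F\ge0$ that is positive on the support of $r$, $\ \mathbb E_r\log F\le D(r\|p)+\log\mathbb E_pF$.*
2. *(Cohen et al. [14].) If any two rows of a kernel $Q$ are within total variation distance $\kappa$, then $D(rQ\|pQ)\le\kappa D(r\|p)$.*
3. *(From Pinsker's inequality.) Suppose that a kernel $P$ on $\Omega$ satisfies $D(\nu P\|\mu)\le(1-1/R)D(\nu\|\mu)$ for all $\nu$. Then the chain, from any start, is within total variation distance $\varepsilon$ of $\mu$ after $\lceil R\log(\log(1/\mu_{\min})/(2\varepsilon^2))\rceil$ steps.*

## 3 Degree-free entropy contraction

Assumption 2.1 is in force throughout this section. All constants depend only on $M$, $\zeta$ and $A$.

### 3.1 The extra half step

Suppose that some spins other than the one at $u$ are revealed under $\nu$, with outcome $\tau$. The law of the spin at $u$ is $\nu_u=\mathbb E\,\nu_u^\tau$. If that spin is redrawn from $\mu^\tau_u$, its law becomes $\mathbb E\,\mu_u^\tau$. This is the half step, and the first proposition gives its cost.

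**Proposition 3.1.** *Let $\tau$ be the restriction of $X\sim\nu$ to a subset of $V\setminus\{u\}$, which may be random but is independent of $X$. Put $\tilde\nu=\mathbb E\,\mu_u^\tau$ and $g=\tilde\nu/\mu_u$. Then $g\le\zeta$ and*

$$
I(u)\le2\,\mathbb E D(\nu_u^\tau\|\mu_u^\tau)+\mathbb E_{\mu_u}(g-1)^2.\tag{4}
$$

*Moreover, for every $\epsilon\in(0,1]$,*

$$
I(u)\le(1+1/\epsilon)\,\mathbb E D(\nu_u^\tau\|\mu_u^\tau)+(1+\epsilon)\zeta^\epsilon D(\tilde\nu\|\mu_u).\tag{5}
$$

*Proof.* Assumption 2.1(b) gives $g\le\zeta$. We have $I(u)=D(\nu_u\|\tilde\nu)+\mathbb E_{\nu_u}\log g$. Apply Theorem 2.1(1) to $\nu_u$, $\tilde\nu$ and $F=g^\epsilon$, and use $\log s\le s-1$. This gives

$$
I(u)\le(1+1/\epsilon)D(\nu_u\|\tilde\nu)+\mathbb E_{\mu_u}\phi(g),\qquad \phi(s)=\frac{s^{1+\epsilon}-1-(1+\epsilon)(s-1)}{\epsilon}.
$$

By joint convexity, $D(\nu_u\|\tilde\nu)\le\mathbb E D(\nu_u^\tau\|\mu_u^\tau)$. Taking $\epsilon=1$ proves (4).

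Both $\phi$ and $h$ vanish to first order at $1$, and $\phi''\le(1+\epsilon)\zeta^\epsilon h''$ on $(0,\zeta]$. Hence $\phi\le(1+\epsilon)\zeta^\epsilon h$ on $[0,\zeta]$, which proves (5). ∎

Our first use of the half step concerns the two ends of an edge.

**Proposition 3.2.** *There is a constant $C_1\ge1$ such that, for all adjacent $u,v\notin T$,*

$$
I(v\mid T)\le C_1\big[I(v\mid T\cup\{u\})+I(u\mid T\cup\{v\})\big].
$$

*Proof.* By conditioning on the spins in $T$ and averaging, we may assume that $T=\emptyset$. Put $\gamma=1/(1+A)$, and choose $\epsilon\in(0,1]$ with $(1+\epsilon)\zeta^\epsilon(1-\gamma)\le1-\gamma/2$.

Let $Q(a,\cdot)=\mu_v^{u\leftarrow a}$. Assumption 2.1(c) and Theorem 2.1(2) give $D(\nu_uQ\|\mu_v)\le(1-\gamma)I(u)$. Now apply (5) at $v$, revealing only $u$, so that $\tilde\nu=\nu_uQ$. We obtain

$$
I(v)\le(1+1/\epsilon)I(v\mid u)+(1-\gamma/2)I(u).
$$

By (1), $I(u)\le I(v)+I(u\mid v)$. The claim follows with $C_1=2(1+1/\epsilon)/\gamma$. ∎

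Next we estimate the quadratic term in (4). Put

$$
e^\tau(v,b)=\mu_v^\tau(b)\,h\big(\nu_v^\tau(b)/\mu_v^\tau(b)\big)\ge0,\qquad\text{so that}\qquad\sum_be^\tau(v,b)=D(\nu_v^\tau\|\mu_v^\tau).
$$

**Proposition 3.3.** *Let $X\sim\nu$, and let $(v_1,\dots,v_m)$ be a random sequence of distinct vertices of $V\setminus\{u\}$, independent of $X$. Its length may be random. Let $\tau_k$ be the restriction of $X$ to $\{v_1,\dots,v_k\}$. Suppose that, for some $B\ge1$,*

$$
\mathbb E\sum_{k=1}^m t^{\tau_{k-1}}(u,c;v_k)\le B\qquad\text{for every spin }c.\tag{6}
$$

*Then*

$$
I(u)\le2\,\mathbb E D(\nu_u^{\tau_m}\|\mu_u^{\tau_m})+8\zeta^2B\;\mathbb E\sum_{k=1}^m\sum_b e^{\tau_{k-1}}(v_k,b)\,t^{\tau_{k-1}}(v_k,b;u).
$$

*Proof.* We apply (4) with $\tau=\tau_m$. For $\sigma=\tau_{k-1}$ and $v=v_k$, define

$$
z_k(b)=\frac{\nu_v^\sigma(b)}{\mu_v^\sigma(b)}-1,\qquad\Gamma_k(b,c)=\mu^\sigma_{vu}(b,c)-\mu_v^\sigma(b)\mu_u^\sigma(c).
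$$

Given the sequence and $\tau_{k-1}$, the spin $X_{v_k}$ has law $\nu_v^\sigma$. Since $\sum_b\Gamma_k(b,c)=0$, the conditional mean of $\mu_u^{\tau_k}(c)-\mu_u^{\tau_{k-1}}(c)$ is $\sum_bz_k(b)\Gamma_k(b,c)$. Summing over $k$ gives

$$
\mu_u(c)\,(g(c)-1)=\mathbb E\sum_{k,b}z_k(b)\Gamma_k(b,c).\tag{7}
$$

The absolute row and column sums of $\Gamma_k$ are

$$
\sum_c|\Gamma_k(b,c)|=2\mu_v^\sigma(b)\,t^\sigma(v,b;u),\qquad\sum_b|\Gamma_k(b,c)|=2\mu_u^\sigma(c)\,t^\sigma(u,c;v).\tag{8}
$$

Let $W=2\zeta B$. The second identity, Assumption 2.1(b) and (6) imply

$$
\mathbb E\sum_{k,b}|\Gamma_k(b,c)|\le W\mu_u(c).\tag{9}
$$

Consider the function $H(z)=z^2/(1+|z|)$. It is even and convex, and $H(0)=0$. It also satisfies

$$
H(Wz)\le W^2H(z),\qquad H(z)\le2h(1+z)\ \ (z\ge-1),\qquad z^2\le\zeta H(z)\ \ (-1\le z\le\zeta-1).
$$

The middle inequality holds because $h''\ge1/(1+|z|)$ between $1$ and $1+z$.

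By (7) and (9), $g(c)-1$ is a combination of the numbers $\pm Wz_k(b)$ with nonnegative weights of total at most one. Jensen's inequality gives

$$
\mu_u(c)H(g(c)-1)\le W\,\mathbb E\sum_{k,b}|\Gamma_k(b,c)|\,H(z_k(b)).
$$

Sum over $c$, using $g\le\zeta$ and the first identity in (8). We find

$$
\mathbb E_{\mu_u}(g-1)^2\le4\zeta W\;\mathbb E\sum_{k,b}e^{\tau_{k-1}}(v_k,b)\,t^{\tau_{k-1}}(v_k,b;u).
$$

Substitution in (4) completes the proof. ∎

### 3.2 The case of the random scan

We apply Proposition 3.3 twice. Revealing all vertices in random order gives entropic independence in the sense of Anari et al. [1].

**Proposition 3.4.** *Let $\eta=2+8\zeta^2M^2$. For every $T\subseteq V$,*

$$
\sum_{u\notin T}I(u\mid T)\le\eta\,I(V\setminus T\mid T).
$$

*Proof.* As before, we may assume that $T=\emptyset$. Let $y_1,\dots,y_n$ be a uniformly random ordering of $V$, and let $\sigma_k$ be the restriction of $X$ to its first $k$ vertices. For each $u$, use the sequence of vertices that precede $u$.

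The event $u\notin\{y_1,\dots,y_{k-1}\}$ has probability $(n-k+1)/n$. Given $y_1,\dots,y_{k-1}$ and $\sigma_{k-1}$, the vertex $y_k$ is uniform among the $n-k+1$ free vertices. By Assumption 2.1(a), the $k$th term of (6) therefore has mean at most $M/n$. So (6) holds with $B=M$.

Now sum the conclusion of Proposition 3.3 over $u$. By (1), the first terms add up to $2D(\nu\|\mu)$. In the second terms, Assumption 2.1(a) gives $\sum_{j>k}t^{\sigma_{k-1}}(y_k,b;y_j)\le M$. They consequently add up to at most

$$
8\zeta^2M^2\,\mathbb E\sum_kD(\nu_{y_k}^{\sigma_{k-1}}\|\mu_{y_k}^{\sigma_{k-1}})=8\zeta^2M^2D(\nu\|\mu).\qquad∎
$$

Revealing only the neighbours of $u$ gives a local estimate. Let $\mathcal P(u,T)$ be the set of self-avoiding paths that start at $u$ and avoid $T$, including the path of length zero. For a path $\omega$, let $|\omega|$ be its number of edges and ${\rm end}(\omega)$ its last vertex.

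**Proposition 3.5.** *Let $\beta=8\zeta^2A^2C_1$ and $L=\beta e^\beta$. For every $T$ and every $u\notin T$,*

$$
I(u\mid T)\le2e^\beta\sum_{\omega\in\mathcal P(u,T)}(L/\Delta)^{|\omega|}\,\ell_{{\rm end}(\omega)}(\nu).\tag{10}
$$

*Proof.* Let $v_1,\dots,v_d$ be the neighbours of $u$ outside $T$, and put

$$
T_k=T\cup\{v_1,\dots,v_k\},\qquad a_k=I(u\mid T_k),\qquad b_k=I(v_k\mid T_{k-1}\cup\{u\}).
$$

By Assumption 2.1(c) and convexity, every influence between adjacent vertices is at most $A/\Delta$.

Fix $j$ and condition on the spins in $T_j$. Apply Proposition 3.3 to the sequence $v_{j+1},\dots,v_d$, with $B=A$, and then average. Since $a_d\le\ell_u(\nu)$ by (3), we obtain

$$
a_j\le2\ell_u(\nu)+\frac{8\zeta^2A^2}{\Delta}\sum_{k>j}I(v_k\mid T_{k-1})\le2\ell_u(\nu)+\frac\beta\Delta\sum_{k>j}(b_k+a_k).
$$

The second inequality is Proposition 3.2.

Let $Z=2\ell_u(\nu)+(\beta/\Delta)\sum_kb_k$. Backward induction on $j$ gives $a_j\le(1+\beta/\Delta)^{d-j}Z$. As $d\le\Delta$, it follows that

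$$
I(u\mid T)\le2e^\beta\ell_u(\nu)+\frac L\Delta\sum_{k=1}^dI(v_k\mid T_{k-1}\cup\{u\}).\tag{11}
$$

The vertex $u$ is pinned in every term of the last sum. Prefixing $u$ to the paths in $\mathcal P(v_k,T_{k-1}\cup\{u\})$, for $k=1,\dots,d$, produces distinct members of $\mathcal P(u,T)$. Hence (10) follows from (11) by induction on $|V\setminus T|$. ∎

We can now prove approximate tensorization of entropy with a degree-free constant.

**Theorem 3.1.** *Suppose that Assumption 2.1 holds, and let $C_*=4e^\beta(2L)^{\eta-1}$. For every law $\nu$ on $\Omega$,*

$$
D(\nu\|\mu)\le C_*\sum_{u\in V}\ell_u(\nu).\tag{12}
$$

*Consequently, each step of Algorithm RS multiplies the relative entropy by at most $1-1/(C_*n)$.*

*Proof.* Let $S$ contain each vertex independently with probability $\theta$, and put $F(\theta)=\mathbb E\,I(S\mid S^c)$. This is a polynomial in $\theta$, and $F(1)=D(\nu\|\mu)$. Differentiating, and using (1) and Proposition 3.4, we get

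$$
\theta F'(\theta)=\mathbb E\sum_{u\in S}\big[I(S\mid S^c)-I(S\setminus\{u\}\mid S^c\cup\{u\})\big]=\mathbb E\sum_{u\in S}I(u\mid S^c)\le\eta F(\theta).
$$

Thus $\theta^{-\eta}F(\theta)$ is nonincreasing, and

$$
D(\nu\|\mu)\le\theta^{-\eta}F(\theta).\tag{13}
$$

Next, expand $I(S\mid S^c)$ by (1), one vertex at a time, and apply (10) to each term. This gives

$$
I(S\mid S^c)\le2e^\beta\sum_{\omega\subseteq S}(L/\Delta)^{|\omega|}\,\ell_{{\rm end}(\omega)}(\nu),
$$

where the sum runs over all directed self-avoiding paths in $S$.

At most $\Delta^k$ paths of length $k$ end at a given vertex. Each has $k+1$ distinct vertices, so it lies in $S$ with probability $\theta^{k+1}$. For $\theta=1/(2L)$ we conclude that

$$
F(\theta)\le2e^\beta\theta\sum_{k\ge0}(\theta L)^k\sum_v\ell_v(\nu)=4e^\beta\theta\sum_v\ell_v(\nu).
$$

Together with (13), this proves (12). Finally, convexity and (2) bound the relative entropy after one step by $D(\nu\|\mu)-n^{-1}\sum_u\ell_u(\nu)$. ∎

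**Remark 3.1.** The passage from entropic independence to (13) is the local-to-global argument of [13, 1], in a differential form close to [11]. In [13], one takes $\theta$ of order $1/\Delta$ or smaller, so that $S$ breaks into small components, and this costs a power of $\Delta$. Sparse subsets were used for the spectral gap in [20, 9]. Here $\theta$ is constant, and $S$ may contain dense regions. They do no harm because the paths in (10) never revisit a vertex. Pinning earlier neighbours in a recursion over self-avoiding paths is reminiscent of Weitz [25].

### 3.3 Extension to the systematic scan

The spin at $i$ is in conditional equilibrium just after its update, but later updates of its neighbours disturb it. We measure the disturbance by comparing an update of $j$, followed by an extra update of $i$, with a joint update of the pair.

**Proposition 3.6.** *Let $K=3AC_1$. For every law $\nu$ on $\Omega$ and all $i\ne j$,*

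$$
\ell_i(\nu P_j)\le\ell_i(\nu)+\mathbf 1_{\{ij\in E\}}\,\frac K\Delta\big(\ell_i(\nu)+\ell_j(\nu)\big).
$$

*Proof.* Let $T=V\setminus\{i,j\}$. The laws $\nu$ and $\nu P_j$ agree off $j$, and $\ell_j(\nu P_j)=0$. Hence (1) gives

$$
\ell_i(\nu P_j)\le I_{\nu P_j}(\{i,j\}\mid T)=I_\nu(i\mid T).\tag{14}
$$

If $ij\notin E$, the claim follows from (3).

Now let $ij\in E$ and $\kappa=A/\Delta$. Fix a pinning on $T$ and suppress it from the notation. Put $\varphi=\nu_i/\mu_i$ and $\psi=\nu_j/\mu_j$. Theorem 2.1(1), with $F=\varphi\psi$, gives

$$
I(i)+I(j)-I(\{i,j\})\le\mathbb E_\mu[\varphi\psi]-1=-\sum_{a,b}m(a,b)(\varphi(a)-1)(\psi(b)-1),
$$

where $m=(1+\kappa)\,\mu_i\otimes\mu_j-\mu_{ij}$. By Assumption 2.1(d), $m\ge0$. Its marginals are $\kappa\mu_i$ and $\kappa\mu_j$.

For $x\in[0,1]$ and $y\ge0$, Young's inequality yields

$$
xy\le(e^x-1-x)+h(1+y)\le\tfrac32h(1-x)+h(1+y),
$$

because $e^x-1-x\le\frac34x^2$ and $h(1-x)\ge\frac12x^2$. Therefore $-(r-1)(s-1)\le\frac32(h(r)+h(s))$ for all $r,s\ge0$. Summing against $m$ and averaging over the pinning, we obtain

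$$
I(i\mid T)+I(j\mid T)-I(\{i,j\}\mid T)\le\tfrac32\kappa\big[I(i\mid T)+I(j\mid T)\big].
$$

By (1), the left side equals $I(i\mid T)-\ell_i(\nu)$. By Proposition 3.2, the right side is at most $3\kappa C_1(\ell_i(\nu)+\ell_j(\nu))$. Combining this with (14) proves the claim. ∎

**Theorem 3.2.** *Suppose that Assumption 2.1 holds. For every ordering of the vertices, one sweep of Algorithm SS satisfies*

$$
D(\nu P_1\cdots P_n\|\mu)\le\Big(1-\frac1{1+C_*Ke^K}\Big)D(\nu\|\mu).
$$

*Proof.* Let $\nu^0=\nu$, $\nu^j=\nu^{j-1}P_j$ and $d_j=\ell_j(\nu^{j-1})$. By (2),

$$
\sum_jd_j=D(\nu\|\mu)-D(\nu^n\|\mu).
$$

Fix $i$. Starting from $\ell_i(\nu^i)=0$, apply Proposition 3.6 for $j=i+1,\dots,n$. At most $\Delta$ of these vertices are adjacent to $i$, so

$$
\ell_i(\nu^n)\le\frac{Ke^K}\Delta\sum_{j\in N(i),\,j>i}d_j.
$$

Each $j$ occurs for at most $\Delta$ values of $i$. Hence

$$
\sum_i\ell_i(\nu^n)\le Ke^K\big[D(\nu\|\mu)-D(\nu^n\|\mu)\big].\tag{15}
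$$

Apply (12) to $\nu^n$ and rearrange. ∎

**Remark 3.2.** Inequality (15) bounds the optimality residual after a sweep by the decrease of the objective, as for a proximal step. It is an entropic relative of the detectability lemma [2]; see also [4]. The two-spin estimate in Proposition 3.6 is a quasi-factorization in the spirit of Cesi [7]. It needs only an upper bound on the density ratio, which is what permits hard constraints.

## 4 Applications to colourings and independent sets

Throughout this section, $\Delta\ge3$.

### 4.1 The case of colourings

Let $d_H$ be the Hamming distance, and let $\mathcal W$ be the associated Wasserstein distance. We say that $(\mathbf C)$ is *coupling independent* with constant $M_0\ge1$ if

$$
\mathcal W(\mu^{\tau,u\leftarrow a},\mu^\tau)\le M_0\tag{16}
$$

for every pinning $\tau$, every free $u$ and every feasible $a$.

**Proposition 4.1.** *Let $\delta>0$ and $q\ge\max\{(1+\delta)\Delta,\Delta+2\}$. If (16) holds, then $(\mathbf C)$ satisfies Assumption 2.1 with constants depending only on $\delta$ and $M_0$.*

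*Proof.* Put $s=q-\Delta$ and $p=4^{-1/\delta}$. Given all other spins, a vertex is uniform on at least $s$ colours. Thus a free vertex takes any given colour with probability at most $1/s$, under every pinning.

Suppose that no pinned neighbour of $u$ has colour $c$. Revealing the free neighbours one at a time shows that all of them avoid $c$ with probability at least $(1-1/s)^\Delta\ge p$. Hence

$$
p/q\le\mu_u^\tau(c)\le1/s.\tag{17}
$$

Part (a) follows from (16), with $M=M_0$.

For part (b), a colour used by a pinned neighbour has probability zero under both laws. For the other colours, (17) gives the bound with $\zeta=\max\{2,(1+1/\delta)/p\}$.

For part (c), let $\rho$ be the distance to be bounded. By (16), the laws $\mu^{\tau,u\leftarrow a}$ and $\mu^{\tau,u\leftarrow a'}$ can be coupled with at most $2M_0$ expected disagreements. If two colourings differ at $k$ vertices, the uniform laws on the colours available at $v$ are within distance $k/s$. So $\rho\le2M_0/(\delta\Delta)$.

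On the other hand, $v$ has at most $\Delta-1$ neighbours pinned by $\tau$. At least $s-1$ colours therefore differ from their colours and from $a$ and $a'$. By (17),

$$
1-\rho\ge\frac{(s-1)p}q\ge\gamma_0:=\frac{\delta p}{2(1+\delta)}.
$$

It follows that $\rho/(1-\rho)\le A/\Delta$ whenever $A\ge2M_0/(\delta\gamma_0)$. This is equivalent to (c).

For part (d), let $\Lambda$ and $\Lambda'$ be the sets of colours left for $u$ and $v$ by their pinned neighbours. Both have at least $s+1$ elements. The pair of spins is uniform on $\{(a,b)\in\Lambda\times\Lambda':a\ne b\}$. Therefore

$$
\frac{\mu^\tau_{uv}(a,b)}{\mu^\tau_u(a)\mu^\tau_v(b)}\le\frac{|\Lambda||\Lambda'|}{(|\Lambda|-1)(|\Lambda'|-1)}\le(1+1/s)^2\le1+\frac3{\delta\Delta}.
$$

So (d) holds if $A\ge3/\delta$. ∎

It remains to verify (16). We recall the flip dynamics $\Phi^\tau$ for a pinning $\tau$. From a colouring $x$, choose a vertex $w$ and a colour $c$ uniformly. If $c\ne x_w$, let $U$ be the component of $w$ in the subgraph induced by the colours $x_w$ and $c$. If $U$ contains no pinned vertex, exchange the two colours on $U$ with probability $p_{|U|}/|U|$, where

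$$
(p_1,\dots,p_6)=\big(1,\tfrac{13}{42},\tfrac16,\tfrac2{21},\tfrac1{21},\tfrac1{84}\big),\qquad p_k=0\ \ (k\ge7).
$$

In all other cases, stay at $x$. The kernel is symmetric, so it preserves $\mu^\tau$.

We use two known results. Let $\alpha^*\approx1.763$ be the solution of $\alpha=e^{1/\alpha}$.

**Theorem 4.1.**

1. *(Vigoda [24]; for pinnings and lists, see [8, 3, 22].) If $q>11\Delta/6$, then for every pinning $\tau$ and all proper colourings $x,y$ extending it,*
$$
\mathcal W(\Phi^\tau(x,\cdot),\Phi^\tau(y,\cdot))\le(1-\kappa_0/n)\,d_H(x,y),\qquad\kappa_0=1-\frac{11\Delta}{6q}.
$$
2. *(Chen and Feng [9], building on [16].) If $G$ is triangle-free and $q\ge(\alpha^*+\delta)\Delta$, then $\mathcal W(\mu^{\tau,u\leftarrow a},\mu^{\tau,u\leftarrow a'})$ is bounded by a constant depending only on $\delta$, for every pinning $\tau$, free $u$ and feasible $a,a'$.*

Our main result is the following.

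**Theorem 4.2.** *For every $\delta>0$ there is a constant $C_\delta$ with the following property. Suppose that either (a) $q\ge(11/6+\delta)\Delta$, or (b) $G$ is triangle-free and $q\ge(\alpha^*+\delta)\Delta$. Then, for $(\mathbf C)$ and every $\varepsilon\in(0,1/4]$:*

1. *Approximate tensorization (12) holds with constant $C_\delta$.*
2. *From any proper colouring, Algorithm RS is within total variation distance $\varepsilon$ of $\mu$ after $C_\delta\,n\log(n\log q/\varepsilon)$ steps.*
3. *From any proper colouring and in any order, Algorithm SS is within total variation distance $\varepsilon$ of $\mu$ after $C_\delta\log(n\log q/\varepsilon)$ sweeps.*

*Proof.* In case (b), condition (16) follows from Theorem 4.1(2) by averaging over $a'$.

In case (a), we use a perturbation argument as in [3, 22]. Let $\sigma=(\tau,u\leftarrow a)$. At a colouring $x$ extending $\sigma$, the kernels $\Phi^\tau$ and $\Phi^\sigma$ differ only in the flips of components that contain $u$. There are at most $q-1$ such flips. Each has probability at most $p_{|U|}/(nq)$ and changes $|U|$ spins. Since $kp_k\le1$ for all $k$,

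$$
\mathcal W(\Phi^\sigma(x,\cdot),\Phi^\tau(x,\cdot))\le1/n.
$$

Stationarity and Theorem 4.1(1) now give

$$
\mathcal W(\mu^\sigma,\mu^\tau)\le\mathcal W(\mu^\sigma\Phi^\sigma,\mu^\sigma\Phi^\tau)+\mathcal W(\mu^\sigma\Phi^\tau,\mu^\tau\Phi^\tau)\le\frac1n+\Big(1-\frac{\kappa_0}n\Big)\mathcal W(\mu^\sigma,\mu^\tau).
$$

Thus (16) holds with $M_0=1/\kappa_0\le1+11/(6\delta)$.

In both cases $q\ge\max\{1.7\Delta,\Delta+2\}$, so Proposition 4.1 applies. Since $\mu_{\min}\ge q^{-n}$, the three claims follow from Theorems 3.1, 3.2 and 2.1(3). ∎

**Remark 4.1.** By Proposition 4.1, the conclusions hold in any range $q\ge\max\{(1+\delta)\Delta,\Delta+2\}$ in which (16) is known with a degree-free constant. The refined couplings of [8, 6] are natural candidates. We have not checked the degree dependence of their constants under pinnings, and we do not claim their thresholds here.

### 4.2 The case of the hard-core model

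The hard-core model gives each independent set $U$ of $G$ a probability proportional to $\lambda^{|U|}$. Its uniqueness threshold is

$$
\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta}\le\frac{12}\Delta.
$$

For $\lambda\le(1-\delta)\lambda_c(\Delta)$, Chen, Liu and Vigoda [12] proved that, under every pinning,

$$
\sum_{v\ne u}\big|\mu_v^{\tau,u\leftarrow1}(1)-\mu_v^{\tau,u\leftarrow0}(1)\big|=O(1/\delta),\tag{18}
$$

with an absolute implied constant. Degree-free optimal mixing of the Glauber dynamics is known in this range [10, 11]. We obtain the corresponding statement for scans.

**Theorem 4.3.** *Let $0<\lambda\le(1-\delta)\lambda_c(\Delta)$. On every graph and in every order, one sweep of Algorithm SS multiplies the relative entropy by at most $1-c_\delta$, where $c_\delta>0$ depends only on $\delta$.*

*Proof.* We verify Assumption 2.1 and apply Theorem 3.2. Part (a) follows from (18).

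Under every pinning, a free vertex is occupied with probability at most $\lambda/(1+\lambda)$. If no pinned neighbour is occupied, this probability is at least $\lambda(1+\lambda)^{-\Delta-1}$. The upper bound gives (c) with $A=12$. The two bounds together give (b) with $\zeta=e^{12}\ge(1+\lambda)^\Delta$.

In (d), the two spins are independent if either vertex is blocked. Otherwise the largest ratio is $(1+2\lambda)/(1+\lambda)\le1+12/\Delta$. ∎

## 5 Conclusions

We have shown that the Glauber dynamics and every systematic scan sample $q$-colourings in $O_\delta(n\log n)$ single-site updates when $q\ge(11/6+\delta)\Delta$, with no restriction on the degree or the girth. An extra exact update of one spin reduces entropy estimates to quadratic ones. It yields both entropic independence and a local recursion along self-avoiding paths, and these combine into a degree-free tensorization of entropy.

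Our constants are very large, and we have not tried to optimize their dependence on $\delta$. The method also does not lower the number of colours for which rapid mixing is known. It does turn any future degree-free proof of coupling independence for $q\ge(1+\delta)\Delta$ into optimal bounds for both samplers.
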